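\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Theoremintro}{Theorem}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Rt}{\mathsf R}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FP}{FPdim}
\title{Bruhat paths and joins of biclosed sets in infinite Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M. Dyer conjectured that the join of two biclosed sets $A,B$ of positive roots is the set $\tau(A\cup B)$ of roots whose reflection is reached from the identity by a Bruhat path with labels in $A\cup B$. This was recently proved for finite Coxeter groups. We show that the conjecture is false in general: it fails whenever the Coxeter diagram contains a cycle, and for every infinite simply laced group. We then prove a corrected formula for all Coxeter groups. The join is obtained by iterating $\tau$, a root of depth $d$ is decided after $d$ iterations, and this bound is optimal for every $d$.
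\end{abstract}

\tableofcontents

\section*{Introduction}
\subsection*{Motivations}
\subsubsection*{The extended weak order}
Let $(W,S)$ be a Coxeter system with set of positive roots $\Phi_+$. A subset of $\Phi_+$ is closed if it contains every root which is a positive combination of two of its elements. It is biclosed if its complement is closed as well. The finite biclosed sets are the inversion sets of the elements of $W$, and inclusion between them is the weak order. When $W$ is infinite, two elements may have no upper bound in the weak order. Dyer proposed to supply the missing joins by using all biclosed sets \cite{Dy19}.

\subsubsection*{Joins and Bruhat paths}
A Bruhat path is a sequence $x_0,\dots,x_n$ in $W$ of increasing lengths such that $x_i=s_{\beta_i}x_{i-1}$, for positive roots $\beta_i$ called its labels. For $U\subset\Phi_+$, set
\[
\tau(U)=\{\gamma\in\Phi_+\mid\text{some Bruhat path from $1$ to $s_\gamma$ has all its labels in }U\}.
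\]
Dyer expected this operator to compute joins. (He multiplies on the right, which gives the same operator after inverting the path.)

\begin{Conjecture}[{\cite[\S2.8]{Dy19}}]
If $A$ and $B$ are biclosed, then $\tau(A\cup B)$ is the least biclosed set containing $A$ and $B$.
\end{Conjecture}

R. Biagioli and L. Perrone proved this in type $A$ and for dihedral groups \cite{BP25}. A. Dermenjian proved it with $\tau$ replaced by $\tau^\infty=\bigcup_k\tau^k$, for two elements of $W$ which have a join in $W$ \cite{De25}. The conjecture was then established for all finite groups by M. Y. Lim \cite{Li26} and by Y. Gao, Y. Peng and H. Xu \cite{GPX26}. The last paper covers every $W$, provided that $A\cup B$ lies in an inversion set. In all these results the join is a finite set, so the case for which biclosed sets were introduced remained open.

\subsubsection*{Main results}
We first give a negative answer.

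\begin{Theoremintro}\label{thm1}
Suppose that the Coxeter diagram of $W$ contains a cycle, or that $W$ has an irreducible affine standard parabolic subgroup with at least four generators. Then there are biclosed sets $A,B$ such that $\tau(A\cup B)$ is not closed. In particular, a simply laced Coxeter group of finite rank satisfies Dyer's conjecture if and only if it is finite.
\end{Theoremintro}

The smallest example is in type $\widetilde A_2$, with $A=\{\alpha_1,\alpha_1+\alpha_3\}$ and $B=\{\alpha_2\}$. The root $2\alpha_1+\alpha_2+\alpha_3$ lies in every closed set containing $A\cup B$, but not in $\tau(A\cup B)$.

We then determine what replaces the conjecture. Define the depth $d(\gamma)$ of a positive root by $\ell(s_\gamma)=2d(\gamma)+1$.

\begin{Theoremintro}\label{thm2}
Let $W$ be any Coxeter group and let $U$ be any union of biclosed sets.
\begin{enumerate}
\item The set $\tau^\infty(U)$ is the least biclosed set containing $U$.
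\item A root $\gamma$ lies in $\tau^\infty(U)$ if and only if it lies in $\tau^{d(\gamma)}(U)$.
\end{enumerate}
Moreover, for every $d\geq1$ there are a Coxeter group of rank $d+1$, two finite biclosed sets $A,B$ and a root of depth $d$ in $\tau^d(A\cup B)\setminus\tau^{d-1}(A\cup B)$.
\end{Theoremintro}

This removes the boundedness hypothesis from Dermenjian's theorem. It also shows that the conjecture cannot be repaired by any fixed power of $\tau$.

The first assertion includes the existence of joins, which is another conjecture of Dyer \cite[\S2.5]{Dy19}. In the literature it is available for finite groups, for affine groups \cite{BS23} and in rank three \cite{BDH26}. We do not assume it, and prove it in the course of the argument.

\subsubsection*{Further directions}
We do not decide the original formula for the infinite groups not covered by Theorem~\ref{thm1}, whose diagrams are forests. Nor do we treat Dyer's conjectures on closures of coclosed and unipodal sets \cite[\S2.5--2.6]{Dy19}.

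\subsection*{Organization of the paper}
\subsubsection*{Proof strategy}
Our three-step paths have a precedent in P. Philippe's proof that affinized Weyl semigroups are graded \cite{Ph23}. There, a relation $x<s_\beta x$ which is not a cover is replaced by an explicit chain, typically of three reflections in a rank two subsystem. The chain is found by changing the base chamber and comparing relative lengths. Here we consider the edge $1\to s_\gamma$, where $\gamma$ lies in a join but in none of the sets being joined. We move the base chamber towards the wall of $\gamma$ until a suitable rank two subsystem appears. In that subsystem we replace the edge by a path of three steps whose labels have smaller depth.

To change the base chamber we need a complete lattice lying above the biclosed sets, on which the simple reflections act. We take it to consist of torsion classes over a preprojective algebra. Such a link is due to Y. Mizuno in finite type \cite{Mi14}, and was proposed in infinite type by W. Dana, D. Speyer and H. Thomas \cite{DST23}. Our reflection functors are those of \cite{CBH98,BK12}. Working inside a fusion category to reach non-crystallographic groups follows \cite{EO04,EH24}, and modifying families over a valuation ring goes back to \cite{La75}.

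\subsubsection*{Organization}
Section~\ref{s1} contains the preliminaries and the three-step paths. Section~\ref{s2} proves Theorem~\ref{thm1} and the lower bound in Theorem~\ref{thm2}. Section~\ref{s3} constructs the auxiliary lattice, and Section~\ref{s4} deduces Theorem~\ref{thm2}.

\section{Preliminaries}\label{s1}
\subsection{Definitions and notation}
We assume that $S$ is finite. Nothing is lost: a Bruhat path ending in a standard parabolic subgroup stays in it, and closedness can be tested in the standard parabolic subgroups of finite rank. We refer to \cite{BB05} for general facts on Coxeter groups.

\subsubsection{Roots}
Let $V$ have basis $(\alpha_s)_{s\in S}$ and bilinear form $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. Let $\Phi=\Phi_+\sqcup\Phi_-$ be the root system, and put $N(x)=\Phi_+\cap x\Phi_-$. For $\beta\in\Phi_+$, the pair $x\to s_\beta x$ is an edge of a Bruhat path if and only if $\beta\notin N(x)$. The operator $\tau$ is order-preserving, and $U\subset\tau(U)$.

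If $\gamma\in\Phi_+$ is not simple, some $s\in S$ satisfies $d(s\gamma)=d(\gamma)-1$. Hence $\gamma$ has a \textbf{descent}, that is, a sequence $(s_1,\dots,s_{d+1})$ with $d=d(\gamma)$ and $\gamma=s_1\cdots s_d\alpha_{s_{d+1}}$. The word $s_1\cdots s_{d+1}\cdots s_1$ is then a reduced expression of $s_\gamma$.

\subsubsection{Change of base chamber}
For $A\subset\Phi_+$ put $P(A)=A\cup-(\Phi_+\setminus A)$. The set $A$ is biclosed if and only if no three elements of $P(A)$ satisfy a linear relation with positive coefficients. So the action of $W$ defined by $P(w\cdot A)=wP(A)$ preserves biclosed sets. Explicitly, $s\cdot A$ consists of $s(A\setminus\{\alpha_s\})$, together with $\alpha_s$ if $\alpha_s\notin A$.

\subsubsection{Reflection subgroups and lines}
We use the following results of \cite{Dy90,Dy91}. A subgroup $W'$ generated by reflections is a Coxeter group. It has a canonical system of simple roots, whose pairwise products are non-positive and whose cone contains the positive roots of $W'$. The Bruhat paths of $W'$ are the Bruhat paths of $W$ contained in $W'$.

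A \textbf{line} is the set $L$ of positive roots in a plane spanned by roots. It generates a dihedral group $W_L$ of order $2m\leq\infty$, with simple roots $\beta_1,\beta_1'$ and simple reflections $r,r'$. Let $\beta_k$ be the root of the reflection $rr'\cdots r$ with $2k-1$ letters, and define $\beta'_k$ symmetrically. In angular order, $L$ reads
\[
\beta_1,\ \beta_2,\ \dots,\ \beta_2',\ \beta_1',
\]
where $\beta_k'=\beta_{m+1-k}$ if $m<\infty$. A subset of $\Phi_+$ is biclosed if and only if it meets each line in an initial or a final segment. We have
\begin{equation}\label{dihedral}
s_{\beta_i}\beta_k=-\beta_{2i-k}\ \text{ if }i\leq k<2i,\qquad s_{\beta_i}\beta_k=\beta'_{k-2i+1}\ \text{ if }k\geq2i.
\end{equation}
If $s_\beta$ is shorter than $s_\gamma$ in $W_L$, then it is smaller in the Bruhat order, so $d(\beta)<d(\gamma)$.

\subsection{Preliminary results}
\subsubsection{Relative lengths}
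For an odd function $\varepsilon:\Phi\to\R$, put $\ell_\varepsilon(x)=\sum_{\eta\in N(x)}\varepsilon(\eta)$. The relative lengths of \cite[\S2.1]{Ph23} are of this form. The second assertion below is due to Dyer and T. Edgar \cite{Ed07}.

\begin{Lemma}\label{length}
Let $x\to s_\beta x$ be an edge, and put $\Delta=\ell_\varepsilon(s_\beta x)-\ell_\varepsilon(x)$.
\begin{enumerate}
\item If $\varepsilon$ is a linear form, then $\Delta$ is a positive multiple of $\varepsilon(\beta)$.
\item If $A$ is biclosed and $\varepsilon$ equals $1$ on $P(A)$, then $\Delta$ is non-zero and has the sign of $\varepsilon(\beta)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The number $\Delta$ is the sum of $\varepsilon$ over $E=x\Phi_+\cap s_\beta x\Phi_-$. The involution $\eta\mapsto\eta'=-s_\beta\eta$ preserves $E$, and its only fixed point is $\beta$. The vector $\eta+\eta'$ is a multiple of $\beta$, and a positive one since $\eta,\eta',\beta\in x\Phi_+$. This proves the first assertion. In the second, $\varepsilon(\eta)$ and $\varepsilon(\eta')$ cannot both be opposite to $\varepsilon(\beta)$.
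\end{proof}

Comparing a path from $1$ to $s_\gamma$ with the single edge $1\to s_\gamma$, we obtain the following.

\begin{Corollary}\label{cor}
If $A$ is biclosed, then $\tau(A)=A$. If a linear form $f$ vanishes at $\gamma$ and is non-negative on the labels of a Bruhat path from $1$ to $s_\gamma$, then it vanishes on all these labels.
\end{Corollary}

\subsubsection{Three-step paths}
Let $(s_1,\dots,s_{d+1})$ be a descent of $\gamma$, and put $\eta_j=s_1\cdots s_{j-1}\alpha_{s_j}$. We say that $A\subset\Phi_+$ \textbf{splits} this descent if, for some $j\leq d$, both $\eta_j$ and $s_{\eta_j}\gamma$ lie in $P(A)$.

\begin{Lemma}\label{three}
If a biclosed set $A$ splits a descent of $\gamma$, then there is a Bruhat path of three steps from $1$ to $s_\gamma$ whose labels lie in $A$ and have depth less than $d(\gamma)$.
\end{Lemma}
\begin{proof}
Let $j$ be as above and let $L$ be the line through $\eta_j$ and $\gamma$. The biclosed set $N(s_1\cdots s_j)\subset N(s_\gamma)$ contains $\eta_j$ but not $\gamma$. Label $L$ so that this set meets it in an initial segment. Then $\beta_1\in N(s_\gamma)$, so $\gamma=\beta_k$ with $2k-1\leq m$, and $\eta_j=\beta_i$ with $i<k$.

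Suppose first that $A\cap L$ is an initial segment. If $k<2i$, then \eqref{dihedral} gives $\beta_{2i-k}\notin A$, which is impossible since $\beta_i\in A$. So $\beta'_{k-2i+1}\in A$. Hence $\beta_1$ and $\beta'_{k-1}$ lie in $A$, and we take the path
\[
1\xrightarrow{\ \beta_1\ }r\xrightarrow{\ \beta'_{k-1}\ }s_{\beta'_{k-1}}r\xrightarrow{\ \beta_1\ }rs_{\beta'_{k-1}}r=s_\gamma .
\]
Otherwise $A\cap L$ is a final segment which contains $\beta_i$ but not $\beta_1$. Then $k\geq3$, the roots $\beta_{k-1},\beta_2',\beta_1'$ lie in $A$, and we take the path
\[
1\xrightarrow{\ \beta'_1\ }r'\xrightarrow{\ \beta'_2\ }r'r\xrightarrow{\ \beta_{k-1}\ }s_{\beta_{k-1}}r'r=s_\gamma .
\]
In both cases the lengths in $W_L$ increase along the path, and the reflections used are shorter than $s_\gamma$ in $W_L$.
\end{proof}

\section{Failure of the one-step formula}\label{s2}
\subsection{Complete diagrams}\label{s21}
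Let $\theta_1,\dots,\theta_n$ be linearly independent roots which form the canonical simple system of a reflection subgroup $W'$. Suppose that $(\theta_i,\theta_j)<0$ for all $i\neq j$, and put $t_i=s_{\theta_i}$. In this subsection we work in $W'$.

By a \textbf{word} we mean a non-empty subword of $t_1t_2\cdots t_n$. No two of the $t_i$ commute, so a word is the only reduced expression of its product. To a word $w=w't_j$ we attach the root $[w]=w'\theta_j$. Its support is the set of letters of $w$, so $[w]$ determines $w$. Let
\[
A'=\{[t_1],[t_1t_3],[t_1t_3t_5],\dots\},\qquad B'=\{[t_2],[t_2t_4],\dots\},\qquad U'=A'\cup B'.
\]
The sets $A'$ and $B'$ are inversion sets of $W'$.

The parity of $t_i$ is that of $i$. A word is \textbf{admissible} if, together with any letter $t_i$ with $i>2$, it contains $t_{i-2}$. Let $b(w)$ be the number of maximal runs of letters of equal parity in $w$. Thus $U'$ consists of the roots $[w]$ with $w$ admissible and $b(w)=1$.

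\begin{Proposition}\label{words}
The root $\gamma=[t_1t_2\cdots t_n]$ lies in every closed set containing $U'$. If $n\geq2$, it does not lie in $\tau^{n-2}(U')$.
\end{Proposition}
\begin{proof}
Let $w$ be admissible with $b(w)\geq2$. Write $w=ut_jv$, where $v$ is the last run. The words $ut_j$ and $uv$ are admissible and shorter than $w$, and
\[
[w]=[uv]-2(\theta_j,[v])\,[ut_j],\qquad(\theta_j,[v])<0.
\]
The first assertion follows by induction on the length of $w$.

Since $b(t_1\cdots t_n)=n$, the second assertion follows from this claim: \emph{if $[w]\in\tau^k(U')$, then $w$ is admissible and $b(w)\leq k+1$.} The claim holds for $k=0$. Let $k\geq1$, and take a Bruhat path from $1$ to $s_{[w]}$ with labels in $\tau^{k-1}(U')$.

Let $t$ be the last letter of $w$, and let $W''$ be generated by the $t_i\neq t$. Write $p(x)$ for the shortest element of $xW''$. The map $p$ preserves the Bruhat order \cite[Proposition 2.5.1]{BB05}, and $p(s_{[w]})=w$. So along the path, $p(x)$ is either $1$ or a subword of $w$ ending with $t$.

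Consider an edge $x\to x'=s_\beta x$ of the path with $p(x)\neq p(x')$. Then $s_\beta p(x')<p(x')$, since otherwise $p(x')\leq p(x)$. By the strong exchange property, $s_\beta p(x')$ is obtained from $p(x')$ by deleting a letter, and $\beta=[u]$ for the prefix $u$ of $p(x')$ ending with that letter. If the letter is $t$, then $p(x)=1$. If not, then $p(x)=s_\beta p(x')$.

We thus obtain words $w_0,w_1,\dots,w_q=w$ ending with $t$, with the following properties.
\begin{itemize}
\item The root $[w_0]$ is a label of the path.
\item For $i\geq1$, the word $w_i$ arises from $w_{i-1}$ by inserting a letter. If $u_i$ is the prefix of $w_i$ ending with this letter, then $[u_i]$ is a label of the path.
\end{itemize}
By induction, $w_0$ and the $u_i$ are admissible and have at most $k$ runs. Their letters together are those of $w$, so $w$ is admissible.

Suppose that $b(w)\geq2$, and let $t'$ be the last letter of $w$ whose parity differs from that of $t$. Being admissible, $w_0$ contains all letters of $w$ of the parity of $t$. If it also contains $t'$, then $w_0=w$ and $b(w)\leq k$. Otherwise $t'$ is the last letter of some $u_i$. This word contains all letters of $w$ of the parity of $t'$, because it is admissible. It also contains all letters of $w_0$ which precede $t'$. So $u_i$ is the whole prefix of $w$ ending with $t'$, and $b(w)=b(u_i)+1\leq k+1$.
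\end{proof}

\subsection{Linear sections}
\begin{Lemma}\label{section}
Let $V'\subset V$ be a subspace such that the canonical simple system of $\Phi\cap V'$ consists of three independent roots with negative pairwise products. Then there are biclosed sets $A,B\subset\Phi_+$ such that $\tau(A\cup B)$ is not closed.
\end{Lemma}
\begin{proof}
Take $A',B',\gamma$ as in Subsection~\ref{s21}, with $n=3$. Since $\Phi$ is countable, there is a linear form $f$ which vanishes on $V'$ and on no root outside $V'$. Put $D=\{\beta\in\Phi_+\mid f(\beta)>0\}$. The sets $A=D\cup A'$ and $B=D\cup B'$ are biclosed.

By Corollary~\ref{cor}, a Bruhat path from $1$ to $s_\gamma$ with labels in $A\cup B$ has its labels in $A'\cup B'$. By Proposition~\ref{words} there is no such path, although $\gamma$ lies in every closed set containing $A\cup B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that $s_1,\dots,s_q$ is a cycle of the diagram. Put $\theta_1=\alpha_{s_1}$, $\theta_2=\alpha_{s_2}$ and $\theta_3=s_3\cdots s_{q-1}\alpha_{s_q}$. The support of $\theta_3$ is $\{s_3,\dots,s_q\}$, so the three roots have disjoint supports and negative pairwise products. Every positive root in their span $V'$ lies in their cone. They therefore form the canonical simple system of $\Phi\cap V'$, and Lemma~\ref{section} applies.

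Next consider an irreducible affine subsystem with at least four generators, and let $\delta$ span the radical of its form. Its finite part is crystallographic and irreducible of rank at least three, so it has two simple reflections $s,t$ with $m_{st}=3$. The roots in the span of $\alpha_s,\alpha_t,\delta$ form a system of type $\widetilde A_2$, and Lemma~\ref{section} applies again.

Finally, the diagram of an infinite simply laced group contains a cycle or a subdiagram of type $\widetilde D$ or $\widetilde E$. For finite groups the conjecture holds by \cite{Li26,GPX26}.
\end{proof}

\section{A lattice above the biclosed sets}\label{s3}
This section proves the following statement, which is all that Section~\ref{s4} uses from it.

\begin{Proposition}\label{model}
There are a complete lattice $\cL$, with extreme elements $0$ and $1$, and a map $\Rt$ from $\cL$ to the subsets of $\Phi_+$, with the following properties. We write $\cL_s^+=\{x\mid\alpha_s\in\Rt(x)\}$ and $\cL_s^-=\cL\setminus\cL_s^+$.
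\begin{enumerate}
\item[(L1)] The map $\Rt$ is order-preserving, $\Rt(0)=\emptyset$ and $\Rt(1)=\Phi_+$.
\item[(L2)] Each $s\in S$ defines an involution $x\mapsto sx$ of $\cL$ such that $\Rt(sx)=s\cdot\Rt(x)$. It is order-preserving on $\cL_s^-$ and on $\cL_s^+$.
\item[(L3)] The set $\cL_s^-$ has a greatest element $m_s$. If $x\in\cL_s^+$ and $x_0=x\wedge m_s$, then $x_0\leq sx_0\leq x$.
\end{enumerate}
\end{Proposition}

\subsection{Modules and reflection functors}
Let $3\leq m<\infty$. The semisimplified Temperley--Lieb category with loop value $-2\cos(\pi/m)$ is a fusion category over $\C$ (see \cite[Chapter XII]{Tu94} and \cite[\S8.18.2]{EGNO15}). Its generating object $X$ has Frobenius--Perron dimension $2\cos(\pi/m)$. It comes with maps $e:X\otimes X\to\mathbf 1$ and $c:\mathbf 1\to X\otimes X$ which satisfy both zigzag identities and $ec=-2\cos(\pi/m)$. For $m=\infty$ the same properties hold for the vector space $X=\C^2$ with a symplectic form, and for $m=2$ they hold for $X=0$.

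Let $\cC$ be the Deligne product of these categories over all pairs $\{s,t\}$. It contains objects $X_{st}=X_{ts}$ with
\[
\FP X_{st}=d_{st}:=2\cos(\pi/m_{st}),\qquad ec=-d_{st}.
\]
The function $\FP$ is additive, multiplicative, and positive on non-zero objects. The zigzag identities give a bijection from maps $a:X_{st}\otimes M\to N$ to maps $a^\dagger=(1\otimes a)(c\otimes1):M\to X_{st}\otimes N$, with inverse $a=(e\otimes1)(1\otimes a^\dagger)$.

Let $k$ be one of the rings $\C$, $\C[[z]]$, $\C((z))$. An object of $\cC$ amounts to a finite family of vector spaces. Extending scalars gives a category $\cC_k$, whose objects are finite families of free $k$-modules of finite rank.

Let $\lambda:V\to k$ be $\R$-linear. A \textbf{module over $k$ with parameter $\lambda$} consists of objects $M_s\in\cC_k$ and maps $a_{st}:X_{st}\otimes M_t\to M_s$ for $s\neq t$, subject to the following relations. Put $\widetilde M_s=\bigoplus_{t\neq s}X_{st}\otimes M_t$, and
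\[
\inn_s=(a_{st})_t:\widetilde M_s\to M_s,\qquad\out_s=(a_{ts}^\dagger)_t:M_s\to\widetilde M_s .
\]
We require that $\inn_s\out_s=\lambda(\alpha_s)$ for all $s$. Morphisms are families of maps $M_s\to N_s$ commuting with the $a_{st}$. We put $\dim M=\sum_s\FP(M_s)\alpha_s$. For $Y\in\cC$, we can form the module $M\otimes Y$.

Fix $s$ and put $E=\out_s\inn_s$ and $E'=E-\lambda(\alpha_s)$. Then $\inn_sE'=0$ and $E'\out_s=0$. We define $K_sM$ and $C_sM$ by changing only $M_s$, $\inn_s$ and $\out_s$.
\begin{itemize}
\item In $K_sM$, the new object is $\ker\inn_s$. The new outgoing map is the inclusion, and the new incoming map is induced by $E'$.
\item In $C_sM$, the new object is the cokernel of $\out_s$ modulo $k$-torsion. The new incoming map is the projection, and the new outgoing map is induced by $E'$.
\end{itemize}
Both constructions are functorial and commute with $-\otimes Y$.

\begin{Lemma}\label{functors}
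The modules $K_sM$ and $C_sM$ have parameter $\lambda\circ s$. If $\lambda(\alpha_s)\neq0$, their dimension is $s(\dim M)$. If moreover $k$ is a field, then $K_sK_sM\cong M$ naturally in $M$.
\end{Lemma}
\begin{proof}
In both modules, $\out_s\inn_s=E'$ and $\inn_s\out_s=-\lambda(\alpha_s)$. The only term of the relation at $t\neq s$ which changes is
\[
a_{ts}a_{st}^\dagger=(e\otimes1)(1\otimes E_{tt})(c\otimes1),
\]
where $E_{tt}=a_{ts}^\dagger a_{st}$ is a diagonal block of $E$. Replacing $E$ by $E'$ adds $d_{st}\lambda(\alpha_s)$ to this term. So the new parameter takes the value $\lambda(\alpha_t+d_{st}\alpha_s)=\lambda(s\alpha_t)$ on $\alpha_t$.

If $\lambda(\alpha_s)\neq0$, then over the fraction field of $k$ we have $\widetilde M_s=\operatorname{im}\out_s\oplus\ker\inn_s$. The map $E$ acts by $\lambda(\alpha_s)$ on the first summand and by $0$ on the second. The remaining assertions follow.
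\end{proof}

\subsection{Reflection of torsion classes}
Let $\cA$ be the category of modules over $\C$ with parameter $0$. It is abelian and its objects have finite length. For a class of objects $\mathcal X$, we write $\mathcal X^\perp$ and ${}^\perp\mathcal X$ for its orthogonals with respect to $\Hom$. A torsion class is a class $\cT$ closed under quotients and extensions; equivalently, $\cT={}^\perp(\cT^\perp)$. The class $\cT^\perp$ is closed under subobjects.

A class is \textbf{stable} if it is preserved by all functors $-\otimes Y$. Since objects of $\cC$ have duals, the orthogonals of a stable class are stable. We let $\cL$ be the set of stable torsion classes. It is closed under intersections, hence is a complete lattice.

Let $\cS_s$ be the class of modules concentrated at $s$. Then
\[
m_s:={}^\perp\cS_s=\{M\mid\inn_s\text{ is surjective}\},\qquad\cS_s^\perp=\{M\mid\out_s\text{ is injective}\}.
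\]
If $\cT\in\cL$ is not contained in $m_s$, it contains a non-zero $M\in\cS_s$. Every object of $\cS_s$ is a summand of some $M\otimes Y$. So exactly one of the inclusions $\cT\subset m_s$ and $\cS_s\subset\cT$ holds.

On $\cA$, the functor $C_s$ is left adjoint to $K_s$. Indeed, a morphism $C_sM\to N$ and a morphism $M\to K_sN$ both amount to a family $(g_t)_{t\neq s}$ commuting with the maps away from $s$, such that the induced map $\tilde g:\widetilde M_s\to\widetilde N_s$ satisfies $\inn_s\,\tilde g\,\out_s=0$ and $\tilde gE=E\tilde g$. It is also clear from the definitions that
\begin{equation}\label{inverse}
C_sK_sM\cong M\ \text{ for }M\in m_s,\qquad K_sC_sN\cong N\ \text{ for }N\in\cS_s^\perp .
\end{equation}

We now define $s\cT\in\cL$ for $\cT\in\cL$.
\begin{itemize}
\item If $\cT\subset m_s$, put $s\cT={}^\perp(K_s(\cT^\perp))=\{M\mid C_sM\in\cT\}$. This class contains $\cS_s$.
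\item If $\cS_s\subset\cT$, let $s\cT$ be the least torsion class containing $C_s\cT$. It is contained in $m_s$, and $(s\cT)^\perp=\{N\mid K_sN\in\cT^\perp\}$.
\end{itemize}
Both maps are order-preserving. By \eqref{inverse}, we have $C_s(s\cT)=\cT$ in the first case and $K_s((s\cT)^\perp)=\cT^\perp$ in the second. So the two maps are mutually inverse. For $\cT\subset m_s$ and $\cT'=s\cT$, with $\cF=\cT^\perp$ and $\cF'=\cT'^\perp$, the same formulas give
\begin{equation}\label{four}
K_s\cT\subset\cT',\qquad K_s\cF\subset\cF',\qquad C_s\cT'\subset\cT,\qquad C_s\cF'\subset\cF .
\end{equation}

\begin{Lemma}\label{sandwich}
Let $\cT\in\cL$ contain $\cS_s$, and put $\cT_0=\cT\cap m_s$. Then $\cT_0\subset s\cT_0\subset\cT$.
\end{Lemma}
\begin{proof}
The map $\inn_s$ induces a morphism $C_sM\to M$ whose kernel and cokernel lie in $\cS_s$. Since $\cS_s\subset\cT$, we deduce that $C_sM\in\cT$ implies $M\in\cT$. This is the second inclusion.

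If $M\in\cT_0$, the morphism is surjective, so $C_sM$ is an extension of two objects of $\cT$. It also lies in $m_s$. Thus $C_sM\in\cT_0$, which is the first inclusion.
\end{proof}

\subsection{The roots of a torsion class}
Let $\gamma\in\Phi_+$. A linear form $f:V\to\R$ is \textbf{$\gamma$-generic} if $\pm\gamma$ are the only roots in its kernel. Such forms exist because $\Phi$ is countable. An \textbf{$f$-family} is a module $M$ over $\C[[z]]$ with parameter $zf$ and with $\dim M\in\R_{>0}\gamma$. Its reduction $\overline M$ modulo $z$ is a non-zero object of $\cA$.

\begin{Lemma}\label{hom}
If $M$ and $N$ are $f$-families, then $\Hom(\overline M\otimes Y,\overline N)\neq0$ for some $Y\in\cC$.
\end{Lemma}
\begin{proof}
Extend scalars to $\C((z))$ and apply successively $K_{s_1},\dots,K_{s_d}$, where $(s_1,\dots,s_{d+1})$ is a descent of $\gamma$. Since $f$ is $\gamma$-generic, each step is an equivalence by Lemma~\ref{functors}. We obtain two non-zero modules $M',N'$ concentrated at $s_{d+1}$. So there is a non-zero morphism $M'\otimes Y\to N'$ for some $Y$. It comes from a non-zero morphism $M\otimes Y\to N$ over $\C((z))$. After multiplication by a suitable power of $z$, this morphism is defined over $\C[[z]]$ and is non-zero modulo $z$.
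\end{proof}

For $\cT\in\cL$ and $\gamma\in\Phi_+$, consider the following two conditions.
\begin{itemize}
\item[$(+)$] For every $\gamma$-generic $f$, some $f$-family has its reduction in $\cT$.
\item[$(-)$] For every $\gamma$-generic $f$, some $f$-family has its reduction in $\cT^\perp$.
\end{itemize}

\begin{Lemma}\label{dichotomy}
Exactly one of these conditions holds. If $\gamma\neq\alpha_s$, the same one holds for $(\cT,\gamma)$ and for $(s\cT,s\gamma)$. For $\gamma=\alpha_s$, condition $(+)$ holds if and only if $\cS_s\subset\cT$.
\end{Lemma}
\begin{proof}
The conditions exclude each other by Lemma~\ref{hom}. For $\gamma=\alpha_s$, the families are the non-zero objects of $\cC_{\C[[z]]}$ placed at $s$. So $(+)$ holds if $\cS_s\subset\cT$, and $(-)$ holds if $\cT\subset m_s$.

Let $\gamma\neq\alpha_s$ and let $M$ be an $f$-family. By Lemma~\ref{functors}, $K_sM$ and $C_sM$ are $(f\circ s)$-families for the root $s\gamma$. The kernel of $\inn_s$ is a direct summand of $\widetilde M_s$. So $\overline{K_sM}$ is a submodule of $K_s\overline M$, with equality if $\overline M\in m_s$. Dually, $\overline{C_sM}$ is a quotient of $C_s\overline M$, with equality if $\overline M\in\cS_s^\perp$.

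In the notation of \eqref{four} we have $\cT\subset m_s$ and $\cF'\subset\cS_s^\perp$. Therefore $K_s$ takes families with reduction in $\cT$ (resp. $\cF$) to families with reduction in $\cT'$ (resp. $\cF'$), and $C_s$ does the reverse. So each condition passes from $(\cT,\gamma)$ to $(s\cT,s\gamma)$ and back. By induction on the depth, one of them always holds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{model}]
Let $\Rt(\cT)$ be the set of $\gamma$ satisfying $(+)$. Lemma~\ref{dichotomy} gives (L1) and (L2), and identifies $\cL_s^-$ with $\{\cT\mid\cT\subset m_s\}$. Property (L3) is then Lemma~\ref{sandwich}.
\end{proof}

\section{Joins and Bruhat paths}\label{s4}
\subsection{The sets $\Rt(x)$ are biclosed}
We first show that chains of $\cL$ can be refined so as to add one root at a time.

\begin{Lemma}\label{refine}
Let $x\leq y$ in $\cL$ and let $\eta\in\Rt(y)\setminus\Rt(x)$. There is a chain $x\leq x'\leq y'\leq y$ such that
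\[
\Rt(y')=\Rt(x')\sqcup\{\eta\}=s_\eta\cdot\Rt(x').
\]
\end{Lemma}
\begin{proof}
If $\eta=\alpha_s$, take $x'=y\wedge m_s$ and $y'=sx'$. By (L3) this is a chain. The inclusion $\Rt(x')\subset s\cdot\Rt(x')$ forces $s\Rt(x')=\Rt(x')$, as required.

Otherwise choose $s$ with $d(s\eta)<d(\eta)$. If $\alpha_s\in\Rt(y)\setminus\Rt(x)$, the first case gives a chain $x\leq x_0\leq y_0\leq y$ with $\Rt(y_0)=\Rt(x_0)\sqcup\{\alpha_s\}$. We then replace $(x,y)$ by $(x,x_0)$ if $\eta\in\Rt(x_0)$, and by $(y_0,y)$ if not. So we may assume that $x$ and $y$ lie both in $\cL_s^+$ or both in $\cL_s^-$. By (L2), $s$ maps $[x,y]$ isomorphically onto $[sx,sy]$. We conclude by induction on the depth.
\end{proof}

\begin{Proposition}\label{biclosed}
For every $x\in\cL$, the set $\Rt(x)$ is biclosed.
\end{Proposition}
\begin{proof}
Start from the chain $0\leq x\leq1$ and enumerate $\Phi_+$. For each root $\eta$ in turn, insert a pair given by Lemma~\ref{refine} between the two consecutive terms at which $\eta$ appears. The union of these finite chains defines a total order $\prec$ on $\Phi_+$, of which $\Rt(x)$ is an initial segment.

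For each $\eta$, the set $A=\{\beta\mid\beta\prec\eta\}$ satisfies $s_\eta\cdot A=A\sqcup\{\eta\}$. Hence, for a positive root $\beta\neq\eta$:
\begin{itemize}
\item if $s_\eta\beta$ is positive, then $\beta$ and $s_\eta\beta$ are on the same side of $\eta$;
\item if $s_\eta\beta$ is negative, then $\beta$ and $-s_\eta\beta$ are on opposite sides of $\eta$.
\end{itemize}

It suffices to show that on each line $L$, the order $\prec$ is the angular order or its reverse. By \eqref{dihedral}, $\beta_k$ lies between $\beta_{k-1}$ and $\beta_{k+1}$, and likewise for the $\beta'_k$. This settles the case of a finite line.

If $L$ is infinite, we may assume that $\beta_1\prec\beta_1'$. From $r\beta_1'=\beta_2$ and $r'\beta_1=\beta_2'$ we get $\beta_1\prec\beta_2$ and $\beta_2'\prec\beta_1'$. So the sequence $(\beta_k)$ increases and the sequence $(\beta_k')$ decreases. Finally $s_{\beta_k}\beta_j'=\beta_{2k+j-1}\succ\beta_k$, so $\beta_j'\succ\beta_k$ for all $j$ and $k$.
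\end{proof}

\subsection{New roots in a join are split}
\begin{Lemma}\label{prime}
Let $x\in\cL$, and suppose that $\Rt(x)$ does not split some descent of $\gamma$. Then the set $\{y\leq x\mid\gamma\notin\Rt(y)\}$ has a greatest element.
\end{Lemma}
\begin{proof}
We argue by induction on $d(\gamma)$. If $\gamma=\alpha_s$, the greatest element is $x\wedge m_s$.

Otherwise let $s$ be the first term of the descent. The remaining terms form a descent of $s\gamma$ which $\Rt(sx)$ does not split. So there is a greatest $u\leq sx$ with $s\gamma\notin\Rt(u)$. We show that $su$ is the required element. Note that $\gamma\notin\Rt(su)$, and let $y\leq x$ satisfy $\gamma\notin\Rt(y)$.

Suppose that $x\in\cL_s^-$. Then $s0\leq sx$ and $\Rt(s0)=\{\alpha_s\}$, so $s0\leq u$ and $u\in\cL_s^+$. Hence $su\leq x$ by (L2). Moreover $sy\leq sx$, so $sy\leq u$ and $y\leq su$.

Suppose that $x\in\cL_s^+$. Then $sx$ and $u$ lie in $\cL_s^-$, so again $su\leq x$. If $y\in\cL_s^+$, then $y\leq su$ as before. If $y\in\cL_s^-$, property (L3) gives the chain
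\[
y\leq x_0\leq sx_0\leq x,\qquad x_0=x\wedge m_s .
\]
Since $\alpha_s\in\Rt(x)$ and the descent is not split, $s\gamma\notin\Rt(x)$. So $s\gamma\notin\Rt(x_0)$, that is, $\gamma\notin\Rt(sx_0)$. As $sx_0\in\cL_s^+$, the case just treated gives $sx_0\leq su$. Hence $y\leq su$.
\end{proof}

\begin{Proposition}\label{join}
Let $(x_i)$ be a family in $\cL$ with join $x$, and put $U=\bigcup_i\Rt(x_i)$. Then $\Rt(x)=\tau^\infty(U)$, and every $\gamma\in\Rt(x)$ lies in $\tau^{d(\gamma)}(U)$.
\end{Proposition}
\begin{proof}
By Proposition~\ref{biclosed} and Corollary~\ref{cor}, $\tau^\infty(U)\subset\Rt(x)$.

Let $\gamma\in\Rt(x)\setminus U$. If $\Rt(x)$ did not split a descent of $\gamma$, the greatest element given by Lemma~\ref{prime} would lie above every $x_i$. It would then equal $x$, which is absurd. So $\Rt(x)$ splits every descent of $\gamma$, and in particular $d(\gamma)\geq1$.

Lemma~\ref{three} now gives a Bruhat path from $1$ to $s_\gamma$ whose labels lie in $\Rt(x)$ and have smaller depth. By induction on the depth, these labels lie in $\tau^{d(\gamma)-1}(U)$. Hence $\gamma\in\tau^{d(\gamma)}(U)$.
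\end{proof}

\subsection{Conclusion}
It remains to see that no biclosed set is missed by $\Rt$.

\begin{Proposition}\label{onto}
Every biclosed set is of the form $\Rt(x)$.
\end{Proposition}
\begin{proof}
For $A$ biclosed, let $x_A$ be the join of all $x$ with $\Rt(x)\subset A$. By Proposition~\ref{join} and Corollary~\ref{cor}, $\Rt(x_A)\subset A$. We show by induction on $d(\gamma)$, for all $A$ at once, that $\gamma\in A$ implies $\gamma\in\Rt(x_A)$.

This holds for simple roots, since $\Rt(s0)=\{\alpha_s\}$. Otherwise choose $s$ with $d(s\gamma)<d(\gamma)$, and put $B=s\cdot A$. Then $s\gamma\in\Rt(x_B)\subset B$. The sets $\Rt(x_B)$ and $B$ contain the same simple roots, so their inclusion is preserved by the action of $s$. Thus $\gamma\in\Rt(sx_B)\subset A$, and $sx_B\leq x_A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Proposition~\ref{onto}, we can write $U=\bigcup_i\Rt(x_i)$. Propositions~\ref{biclosed} and~\ref{join} show that $\tau^\infty(U)$ is biclosed and give the second assertion. By Corollary~\ref{cor}, $\tau^\infty(U)$ lies in every biclosed set containing $U$.

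For the optimality, take a Coxeter system of rank $n=d+1$ in which no two generators commute. Apply Proposition~\ref{words} to its simple roots. The root $\gamma=[t_1\cdots t_n]$ has depth at most $d$ and lies in the closed set $\tau^\infty(A'\cup B')$, hence in $\tau^d(A'\cup B')$. It does not lie in $\tau^{d-1}(A'\cup B')$. By the second assertion, its depth is therefore exactly $d$.
\end{proof}

\end{document}
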